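\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diffmu}{\mathrm{Diff}_\mu}
\newcommand{\g}{\mathfrak g}
\newcommand{\Hs}{\mathcal H}
\newcommand{\tconj}{t_{\mathrm{conj}}}
\newcommand{\tcut}{t_{\mathrm{cut}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgrad}{sgrad}
\DeclareMathOperator{\grad}{grad}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}{Example}

\title[Conjugate points and least action]{Two-dimensional ideal flows minimize the action locally up to their first conjugate point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The motion of an ideal fluid on a compact surface is a geodesic in the group of area-preserving diffeomorphisms, and it stops minimizing the action once it has passed a conjugate point. We prove a converse. Before its first conjugate point, such a geodesic has strictly smaller action than every other path with the same endpoints that is close to it in mean square, however large the derivatives of that path are. In dimension two, the first local cut point in the sense of Shnirelman is therefore the first conjugate point. We deduce that the cut time is continuous, that the exponential map is a diffeomorphism inside the cut locus, and that a cut point is either conjugate or reached by a second minimizing sequence. The results hold for steady and nonsteady flows on every compact oriented surface, with or without boundary.
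\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Arnold~\cite{arnold} showed that the flows of an ideal fluid in a manifold $M$ are the geodesics of the kinetic energy metric on the group $\Diffmu(M)$ of volume-preserving diffeomorphisms, or volumorphisms. Ebin and Marsden~\cite{EM} proved that this metric has a smooth exponential map in the Sobolev topology $H^s$. A flow is thus a critical point of the action among paths with fixed endpoints, and one would like to know for how long it is a minimum.

In finite dimensions the local answer is Jacobi's theorem: a geodesic minimizes among nearby curves before its first conjugate point, and not after. This is a main reason to look for conjugate points in hydrodynamics. The first ones were found by Misio{\l}ek on spheres~\cite{M93} and on the flat torus~\cite{M96}. Many more were found by Drivas et al.~\cite{DMSY}, Preston~\cite{P23} and Suri~\cite{suri}, and Le Brigant and Preston~\cite{LBP} showed that they occur along all the Kolmogorov flows $\psi=-\cos mx\cos ny$ with $m,n\ge1$. On a surface the exponential map is Fredholm~\cite{EMP,BMP} and there is a Morse index theorem~\cite{MP}.

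These results supply one half of Jacobi's theorem: past a conjugate point, a flow can be shortened. For the other half, the Gauss lemma only compares a geodesic with paths that are close to it in $H^s$; see~\cite{M96}. The metric, however, is an $L^2$ metric. A path can be very close to a geodesic in position and in velocity, in mean square, while it has violent small-scale structure or sends a few particles far away. The difficulty was noticed already in~\cite[Section 15.2]{EM}, and it is discussed by Drivas, Heslin and Misio{\l}ek~\cite{DHM}. Shnirelman~\cite{S94} introduced \emph{local cut points}, past which there are shorter paths arbitrarily close to the geodesic, and proved that in dimension three every sufficiently long geodesic has one. How cut points are related to conjugate points was left open; see \cite[Chapter IV]{AK} and \cite[Section 2]{DMSY}. The latter paper also observes that the classical description of the cut locus depends on local compactness, which is missing here.

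The main sufficient condition for minimality is due to Brenier~\cite{B89}: in a convex domain a flow minimizes on $[0,T]$ if its pressure satisfies $T^2\nabla^2p\le\pi^2$. It is adapted in~\cite{DHM} to show that on flat tori the geodesics in a small $H^s$ normal neighborhood are minimizing. This condition treats each particle separately, and it can fail long before any conjugate point appears in the group.

\subsection{Contributions}

We prove the missing half of Jacobi's theorem on every compact oriented surface. Before its first conjugate point, a geodesic is a strict local minimizer of the action for the $L^2$ distance between paths (Theorem~\ref{jacobi}). The first local cut point is therefore the first conjugate point, for every notion of closeness between $L^2$ and $H^s$.

We then obtain the structure of the cut locus (Theorem~\ref{cutlocus}). The cut time is positive and continuous. The exponential map is a diffeomorphism on the set of velocities that have not reached it, and the squared distance is smooth on the image. At a cut point there is either a conjugate point or a second minimizing sequence. For surfaces, this extends the minimizing property in~\cite[Theorem 3.1]{DHM} from small neighborhoods on the flat torus to the whole interior of the cut locus on any surface.

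Both results rest on a second-order expansion of the action whose remainder is controlled by the kinetic energy of the perturbation alone (Theorem~\ref{expansion}). Its proof uses the action function behind the Calabi invariant, which Eliashberg and Ratiu~\cite{ER} used to bound $L^2$ lengths from below. The difficulty it overcomes, namely oscillation and concentration in a sufficiency theorem, is familiar from the work of Grabovsky and Mengesha~\cite{GM} on quasiconvex integrals.

\subsection{Outline}

Section~\ref{background} recalls the action, the index form and the two kinds of cut points. Section~\ref{mainresults} states the three theorems and derives them from an estimate for closed paths of volumorphisms, which is proved in Section~\ref{loops}. Section~\ref{questions} lists some questions that remain. The Appendix proves the standard facts about the index form in the form in which we need them.

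\section{Background}\label{background}

\subsection{Volumorphisms and the action}

Let $M$ be a smooth compact connected oriented Riemannian surface, possibly with boundary, with area form $\mu$ and total area $|M|$. Fix an integer $s\ge4$. We write $\Diffmu(M)$ for the identity component of the group of $H^s$ volumorphisms. Its tangent space $\g$ at the identity consists of the divergence-free $H^s$ vector fields tangent to $\partial M$, and $\Hs$ denotes the closure of $\g$ in $L^2$. We write $\|\cdot\|$ for the norm of $L^2(M)$ and $\|\cdot\|_T$ for that of $L^2([0,T]\times M)$.

Vector fields and $1$-forms are identified by the metric when we apply the orthogonal projection $P$ onto $\Hs$. Pullbacks of vector fields and of forms have their usual, different, meanings. We use the following facts from Hodge theory~\cite{schwarz}. The kernel of $P$ consists of the exact forms, $P$ is bounded on each $H^k$, and
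\begin{equation}\label{gaffney}
\|\xi\|_{H^1}\le C\big(\|\xi\|+\|d\xi\|\big)\qquad\text{for }\xi\in\Hs .
\end{equation}
Since $M$ is two-dimensional, $H^1\subset L^p$ for all $p<\infty$, $H^3\subset C^1$ and $H^4\subset C^2$.

A \emph{path} is a piecewise $C^1$ map $\eta\colon[0,T]\to\Diffmu(M)$. Its velocity field and its action are
$$u^\eta_t=\dot\eta_t\circ\eta_t^{-1},\qquad E(\eta)=\tfrac12\|u^\eta\|_T^2 .$$
The distance $d$ between two volumorphisms is the infimum of the lengths $\int_0^T\|u^\eta_t\|\,dt$ of the paths joining them, and the infimum of the actions of these paths is $d^2/(2T)$. The distance is continuous in the $H^s$ topology, because short segments in a chart have small length.

For $u_0\in\g$, the geodesic $\gamma_t=\exp(tu_0)$ exists for all time and depends smoothly on $u_0$~\cite{wolibner,EM}. Its velocity $u=u^\gamma$ solves the Euler equation $\partial_tu+\nabla_uu=-\grad p$, is continuous in time with values in $H^s$ and $C^1$ with values in $H^{s-1}$, and has constant norm $\|u_t\|=\|u_0\|$. Kelvin's circulation theorem says that
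\begin{equation}\label{kelvin}
\gamma_t^*u_t^\flat-u_0^\flat\quad\text{is exact.}
\end{equation}
The initial vorticity $\omega\in C^1(M)$ is defined by $du_0^\flat=\omega\mu$.

\subsection{Conjugate points and the index form}

The point $\gamma_t$ is \emph{conjugate} to the identity if $D\exp(tu_0)$ is not an isomorphism. The set of such $t>0$ is closed and bounded away from zero. We denote its least element by $\tconj(u_0)$, with the value $\infty$ if the set is empty. The operator $D\exp(tu_0)$ is Fredholm of index zero, by~\cite{EMP} for closed surfaces and by~\cite{BMP} for surfaces with boundary. So at a conjugate point it has a nontrivial kernel.

We write a vector field along $\gamma$ as $D\gamma_t\,Y_t$, with $Y_t$ divergence-free. The index form is then
\begin{equation}\label{index}
I(Y)=\int_0^T\!\!\int_M\Big(|D\gamma_t\,\dot Y_t|^2+\omega\,\mu(Y_t,\dot Y_t)\Big)\,d\mu\,dt ;
\end{equation}
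see~\cite{MP,LLP}. For $Y_t=\sgrad(g_t\circ\gamma_t)$ this is the formula used in~\cite{P23,LBP}. We take \eqref{index} as the definition of $I$ on all of $H^1([0,T];\Hs)$, without conditions at the endpoints.

The second term equals $\int_0^T\langle KY,\dot Y\rangle\,dt$, where $KY=P(\omega\,\iota_Y\mu)$. The operator $K$ is antisymmetric on $\Hs$. It is compact by \eqref{gaffney}, since $d(KY)=Y(\omega)\,\mu$. Consequently \emph{the second term of $I$ is continuous along weakly convergent sequences in $H^1([0,T];\Hs)$}. Indeed, if $Y^n\rightharpoonup Y$ then $KY^n_t\to KY_t$ in norm for every $t$, boundedly, while $\dot Y^n\rightharpoonup\dot Y$.

The next statement is a version of the Morse index theorem of~\cite{MP}. It is proved in the Appendix.

\begin{proposition}\label{morse}
If $T<\tconj(u_0)$, there is $c>0$ such that $I(Y)\ge c\|\dot Y\|_T^2$ for all $Y\in H^1_0([0,T];\Hs)$. If $T>\tconj(u_0)$, there is a smooth time-dependent field $W_t\in\g$, vanishing at $t=0$ and $t=T$, such that $I(\gamma^*W)<0$.
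\end{proposition}

\subsection{Cut points and local cut points}

The \emph{cut time} $\tcut(u_0)\in[0,\infty]$ is the supremum of the times $T$ such that $d(\id,\gamma_T)=T\|u_0\|$. For $T>0$, the geodesic minimizes the action on $[0,T]$ among all paths with its endpoints if and only if $T\le\tcut(u_0)$.

To define local minimality we use the mean square distance between paths,
$$\rho(\eta,\gamma)^2=\int_0^T\!\!\int_M\dist\big(\eta_t(x),\gamma_t(x)\big)^2\,d\mu\,dt .$$
The \emph{local cut time} is the infimum of the times $T$ for which there are paths $\eta$ with the same endpoints as $\gamma|_{[0,T]}$, with smaller action, and with $\rho(\eta,\gamma)$ arbitrarily small.

\subsection{Remark on the link with generalized flows}\label{remark}

Jacobi's theorem is false if the competitors are allowed to be discontinuous. Let $\gamma$ be the rotation of the unit disc at unit angular speed. It has no conjugate points, because $\omega$ is constant and the second term of \eqref{index} integrates to zero. For $\pi<T<2\pi$, let the particles in a small concentric disc turn backwards through the angle $2\pi-T$, while the others move as before. This path of measure-preserving maps has the same endpoints as $\gamma$ and smaller action, and it is as close to $\gamma$ as we like.

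In particular, the theorem fails among Brenier's generalized flows~\cite{B89}, and it cannot be proved by an argument that is also valid for them. Continuity of the competitors will enter through the identities \eqref{circulation} and \eqref{area} below.

\section{Main results}\label{mainresults}

We begin with the expansion of the action. The path $\eta$ in the statement is arbitrary, and no norm of it other than $\eps$ appears in the estimates.

\begin{theorem}\label{expansion}
Let $\gamma$ be the geodesic with initial velocity $u_0\in\g$, and let $\eta$ be a path on $[0,T]$ with $\eta_0=\id$ and $\eta_T=\gamma_T$. Put
$$v_t=\gamma_t^*(u^\eta_t-u_t),\qquad Y_t=\int_0^tv_\tau\,d\tau,\qquad\eps=\|v\|_T .$$
Then
\begin{equation}\label{taylor}
\big|E(\eta)-E(\gamma)-\tfrac12I(Y)\big|\le C\|u_0\|_{C^2}\,\eps^{9/4},
\end{equation}
and for every $C^1$ vector field $\theta$,
\begin{equation}\label{endpoint}
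|\langle\theta,Y_T\rangle_{L^2}|\le C\|\theta\|_{C^1}\,\eps^2 .
\end{equation}
The constant $C$ depends only on $M$ and $T$.
\end{theorem}

\begin{proof}
The maps $\phi_t=\gamma_t^{-1}\circ\eta_t$ form the flow of $v$, and $\phi_0=\phi_T=\id$. The field $v$ is piecewise continuous in time with values in $H^{s-1}\subset H^3$. Since $u^\eta=u+\gamma_*v$, Kelvin's theorem \eqref{kelvin} gives
\begin{align*}
E(\eta)-E(\gamma)&=\tfrac12\|\gamma_*v\|_T^2+\int_0^T\!\!\int_M(\gamma_t^*u_t^\flat)(v_t)\,d\mu\,dt\\
&=\tfrac12\int_0^T\!\!\int_M|D\gamma_t\,\dot Y_t|^2\,d\mu\,dt+\int_0^T\!\!\int_Mu_0^\flat(v_t)\,d\mu\,dt .
\end{align*}
Both estimates now follow from Proposition~\ref{loopprop} in Section~\ref{loops}, applied with $\alpha=u_0^\flat$.
\end{proof}

Note that $\eps$ is comparable to $\|u^\eta-u\|_T$, with constants that depend only on the $C^1$ norms of the maps $\gamma_t^{\pm1}$. Since $\eta_t=\gamma_t\circ\phi_t$, and $\phi_t$ moves points by at most $\sqrt T\eps$ in $L^2$, we also have
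\begin{equation}\label{rhobound}
\rho(\eta,\gamma)\le C_\gamma\|u^\eta-u\|_T ,
\end{equation}
where $C_\gamma$ depends on the same norms and on $T$.

The next theorem is our principal result. Its second part is known~\cite{M96,MP}, and we include it to make the statement complete.

\begin{theorem}\label{jacobi}
Let $\gamma$ be the geodesic with initial velocity $u_0\in\g$.
\begin{enumerate}
\item If $T<\tconj(u_0)$, there are $c,\delta>0$ such that every path $\eta$ with the same endpoints as $\gamma|_{[0,T]}$ and with $\rho(\eta,\gamma)<\delta$ satisfies
$$E(\eta)-E(\gamma)\ge c\,\|u^\eta-u^\gamma\|_T^2 .$$
The same constants work for all geodesics whose initial velocity lies in some neighborhood of $u_0$ in $\g$.
\item If $T>\tconj(u_0)$, there are paths with the same endpoints as $\gamma|_{[0,T]}$ and smaller action, arbitrarily close to $\gamma$ in $C^1([0,T];\Diffmu(M))$.
\end{enumerate}
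Hence the local cut time of $\gamma$ equals $\tconj(u_0)$.
\end{theorem}

\begin{proof}
Suppose (1) fails. Then there are initial velocities $u_0^n\to u_0$ in $\g$, with geodesics $\gamma^n$ and velocity fields $u^n$, and paths $\eta^n$ with the same endpoints as $\gamma^n$ and velocity fields $w^n$, such that
\begin{equation}\label{contra}
\rho(\eta^n,\gamma^n)\to0,\qquad E(\eta^n)-E(\gamma^n)<\tfrac1n\|w^n-u^n\|_T^2 .
\end{equation}
Since $\|w^n-u^n\|_T^2\le4E(\eta^n)+4E(\gamma^n)$, the actions are bounded and $\limsup E(\eta^n)\le E(\gamma)$.

We first show that the velocities converge. Embed $M$ isometrically in some $\R^N$. Then $\eta^n\to\gamma$ in $L^2([0,T]\times M;\R^N)$, so $\dot\eta^n\rightharpoonup\dot\gamma$ weakly, while $u_t\circ\eta^n_t\to u_t\circ\gamma_t$ strongly in the same space. Therefore
$$\int_0^T\langle w^n,u\rangle\,dt=\int_0^T\!\!\int_M\dot\eta^n_t\cdot(u_t\circ\eta^n_t)\,d\mu\,dt\longrightarrow\|u\|_T^2 .$$
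Together with $\limsup\|w^n\|_T\le\|u\|_T$, this gives $\|w^n-u\|_T\to0$.

Let $Y^n$ and $\eps_n$ be the quantities that Theorem~\ref{expansion} attaches to $\gamma^n$ and $\eta^n$. Then $\eps_n\to0$, and $\eps_n>0$ because the inequality in \eqref{contra} is strict. Put $Z^n=Y^n/\eps_n$, so that $Z^n_0=0$ and $\|\dot Z^n\|_T=1$. The coefficients of the index form of $\gamma^n$ converge uniformly to those of the index form $I$ of $\gamma$. So \eqref{taylor} and \eqref{contra} give
\begin{equation}\label{limsup}
\limsup I(Z^n)\le0 .
\end{equation}

Pass to a subsequence with $Z^n\rightharpoonup Z$ in $H^1([0,T];\Hs)$. Then $Z_0=0$, and \eqref{endpoint} gives $Z_T=0$, so Proposition~\ref{morse} applies to $Z$. The second term of $I$ is weakly continuous and the first is an equivalent Hilbert norm on the derivatives. Hence, for some $c>0$,
\begin{align*}
I(Z^n)&=I(Z)+\|\gamma_*(\dot Z^n-\dot Z)\|_T^2+o(1)\\
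&\ge c\big(\|\dot Z\|_T^2+\|\dot Z^n-\dot Z\|_T^2\big)+o(1)=c+o(1).
\end{align*}
This contradicts \eqref{limsup} and proves (1).

For (2), take $W$ from Proposition~\ref{morse}. Let $\Phi^r_t$ be the time-$r$ map of the vector field $W_t$, and put $\eta^r_t=\Phi^r_t\circ\gamma_t$. These paths have the same endpoints as $\gamma$ and converge to it as $r\to0$. Their velocities are $u+r(\partial_tW+[u,W])+O(r^2)$, and
\begin{equation}\label{pull}
\partial_t(\gamma^*W)=\gamma^*(\partial_tW+[u,W]).
\end{equation}
So $Y=r\gamma^*W+O(r^2)$ in $H^1([0,T];\Hs)$, and \eqref{taylor} gives
$$E(\eta^r)-E(\gamma)=\tfrac12r^2I(\gamma^*W)+O(|r|^{9/4}),$$
which is negative for small $r\ne0$.
\end{proof}

To pass from local to global minimality we need a substitute for compactness. The following lemma says that almost minimizing paths cannot branch off a geodesic. Its last step is the relative energy argument used for weak-strong uniqueness in~\cite{BDS}.

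\begin{lemma}\label{branch}
Let $u$ be the velocity of a geodesic on $[0,T]$. Let $\eta^n$ be paths on $[0,T]$ with bounded actions and velocities $w^n$, such that
$$E(\eta^n)-\frac{d(\eta^n_0,\eta^n_T)^2}{2T}\longrightarrow0 .$$
If $w^n\to u$ in $L^2(J\times M)$ for some nontrivial interval $J\subset[0,T]$, then $\|w^n-u\|_T\to0$.
\end{lemma}

\begin{proof}
Let $L_n\ge d(\eta^n_0,\eta^n_T)$ be the length of $\eta^n$. Then
$$\int_0^T\big(\|w^n_t\|-L_n/T\big)^2\,dt=2E(\eta^n)-L_n^2/T\longrightarrow0 .$$
Looking at $J$, we see that $L_n/T\to\|u_0\|$. Hence $\|w^n_t\|^2\to\|u_0\|^2$ in $L^1(0,T)$.

Let $W_t\in\g$ be smooth and vanish at $t=0$ and $t=T$, and define $\Phi^r_t$ as in the previous proof. Uniformly in $n$,
$$E(\Phi^r\circ\eta^n)=E(\eta^n)+r\int_0^T\langle w^n,\partial_tW+\nabla_{w^n}W\rangle\,dt+O(r^2).$$
The left side is at least $E(\eta^n)-o(1)$ for every $r$, so the coefficient of $r$ tends to zero. Since the $w^n$ are bounded in $L^2$, this remains true for $W=\chi(t)u$ with $\chi\in C_c^\infty(0,T)$, by approximation in $C^1([0,T];H^{s-1})$. By the Euler equation, and because $w^n-u\in\Hs$,
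$$\langle w^n,\partial_tu+\nabla_{w^n}u\rangle=\langle w^n,\nabla_{w^n-u}u\rangle=\langle w^n-u,\nabla_{w^n-u}u\rangle .$$
Put $e_n(t)=\|w^n_t-u_t\|^2=\|w^n_t\|^2+\|u_0\|^2-2\langle w^n_t,u_t\rangle$. We have shown that
$$\Big|\int_0^T\chi'e_n\,dt\Big|\le2\|\nabla u\|_{L^\infty}\int_0^T|\chi|\,e_n\,dt+o(1).$$

The functions $\langle w^n_t,u_t\rangle$ are bounded in $L^2(0,T)$. So every subsequence of $e_n$ has a further subsequence that converges weakly in $L^1(0,T)$, to some $e\ge0$. This limit satisfies $|e'|\le2\|\nabla u\|_{L^\infty}\,e$ in the sense of distributions, and it vanishes on $J$. By Gronwall's inequality $e=0$. Hence $\int_0^Te_n\,dt\to0$.
\end{proof}

We can now describe the cut locus. A \emph{minimizing sequence} is a sequence of paths with given endpoints whose actions tend to the infimum.

\begin{theorem}\label{cutlocus}
Let $\gamma$ be the geodesic with initial velocity $u_0\in\g$.
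\begin{enumerate}
\item We have $0<\tcut\le\tconj$, and $\tcut\colon\g\to(0,\infty]$ is continuous.
\item If $T<\tcut(u_0)$, there is $c>0$ such that $E(\eta)-E(\gamma)\ge c\|u^\eta-u^\gamma\|_T^2$ for \emph{every} path $\eta$ with the same endpoints as $\gamma|_{[0,T]}$.
\item The exponential map sends the open star-shaped set $\{\tcut>1\}$ diffeomorphically onto an open subset of $\Diffmu(M)$, on which $d(\id,\cdot)^2$ is smooth.
\item If $T=\tcut(u_0)<\infty$, then $\gamma_T$ is conjugate to the identity, or there is a minimizing sequence $\eta^n$ from $\id$ to $\gamma_T$ with $\inf_n\rho(\eta^n,\gamma)>0$. Neither of these can happen at a time $T<\tcut(u_0)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem~\ref{jacobi}(2) shows that $\tcut\le\tconj$. We will use the following observation several times. Suppose that $T<\tcut(u_0)$, that $u_0^n\to u_0$ in $\g$, and that the paths $\eta^n$ have the same endpoints as the corresponding geodesics $\gamma^n|_{[0,T]}$. Then
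\begin{equation}\label{claim}
\limsup E(\eta^n)\le E(\gamma)\quad\Longrightarrow\quad\rho(\eta^n,\gamma^n)\to0 .
\end{equation}
To see this, choose $T'$ with $T<T'<\tcut(u_0)$, and continue $\eta^n$ by $\gamma^n$ on $J=[T,T']$. The actions of the extended paths have upper limit at most
$$\tfrac12T'\|u_0\|^2=\frac{d(\id,\gamma_{T'})^2}{2T'}=\lim\frac{d(\id,\gamma^n_{T'})^2}{2T'} .$$
So Lemma~\ref{branch} applies on $[0,T']$, and \eqref{claim} follows from \eqref{rhobound}.

(1) The cut time is upper semicontinuous because $d$ and $\exp$ are continuous. If it were not lower semicontinuous, we would have $u_0^n\to u_0$ and a time $T$ with $\tcut(u_0^n)<T<\tcut(u_0)$. There would be paths $\eta^n$ with the same endpoints as $\gamma^n|_{[0,T]}$ and smaller action. By \eqref{claim} this contradicts Theorem~\ref{jacobi}(1). Finally $\tcut(0)=\infty$ and $\tcut(ru_0)=\tcut(u_0)/r$ for $r>0$, so continuity at $0$ gives positivity.

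(2) Otherwise there are paths with $E(\eta^n)-E(\gamma)<\frac1n\|u^{\eta^n}-u^\gamma\|_T^2$. As in the proof of Theorem~\ref{jacobi}, this implies $\limsup E(\eta^n)\le E(\gamma)$. Again \eqref{claim} contradicts Theorem~\ref{jacobi}(1).

(3) The set is open by (1). On it $\tconj>1$, so $\exp$ is a local diffeomorphism. It is injective, since by (2) the minimizer is unique. On the image we have $d(\id,\cdot)^2=\|\exp^{-1}(\cdot)\|^2$, which is smooth.

(4) Suppose $T=\tcut(u_0)<\tconj(u_0)$, and put $u_0^n=(1+\frac1n)u_0$. Then $\tcut(u_0^n)<T$, so there are paths $\eta^n$ with the same endpoints as $\gamma^n|_{[0,T]}$ and smaller action. By Theorem~\ref{jacobi}(1), $\rho(\eta^n,\gamma^n)\ge\delta$ for large $n$. Continue $\eta^n$ by running $\gamma$ backwards from $\gamma_{T+T/n}$ to $\gamma_T$, and rescale time to $[0,T]$. This gives a minimizing sequence from $\id$ to $\gamma_T$. Paths of bounded action are uniformly H\"older continuous in time with values in $L^2$, so the modification changes $\rho$ by $o(1)$. Hence the sequence eventually stays at distance at least $\delta/2$ from $\gamma$. The last assertion follows from $\tcut\le\tconj$ and \eqref{claim}.
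\end{proof}

\begin{example}
Consider the Kolmogorov flow $\psi=-\cos mx\cos ny$ on the flat torus, with $m,n\ge1$. Its first conjugate time is finite by~\cite{LBP}. By Theorem~\ref{jacobi}, this is exactly the time at which the flow stops being a local minimizer in mean square. In other words, the linear variations studied in~\cite{LBP} are the first to lower the action, and no nearby nonlinear rearrangement does so earlier.
\end{example}

\begin{example}
The rotation of the disc in Section~\ref{remark} has $\tconj=\infty$. It has $\tcut=\pi$, by Brenier's condition and comparison with the opposite rotation, which realizes the second case of Theorem~\ref{cutlocus}(4). It is nevertheless a strict local minimizer on every time interval. The same holds for the Arnold stable flows on the disc, annulus and channel that are shown in~\cite{DMSY} to have no conjugate points. These geodesics have no local cut point at all, in contrast with Shnirelman's theorem in dimension three.
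\end{example}

\section{The estimate for loops}\label{loops}

It remains to prove the following proposition, which does not involve the Euler equation.

\begin{proposition}\label{loopprop}
Let $v_t$, $0\le t\le T$, be a divergence-free field tangent to $\partial M$, piecewise continuous in $t$ with values in $H^3$, whose flow $\phi_t$ satisfies $\phi_T=\id$. Put $Y_t=\int_0^tv_\tau\,d\tau$ and $\eps=\|v\|_T$. For a $1$-form $\theta$, put
$$X(\theta)=\int_0^T\!\!\int_M\theta(v_t)\,d\mu\,dt .$$
Then $|X(\theta)|\le C\|\theta\|_{C^1}\eps^2$. Moreover, if $\alpha$ is a $1$-form of class $H^4$ and $d\alpha=\omega\mu$, then
\begin{equation}\label{loopest}
\Big|X(\alpha)-\frac12\int_0^T\!\!\int_M\omega\,\mu(Y_t,v_t)\,d\mu\,dt\Big|\le C\|\alpha\|_{C^2}\,\eps^{9/4}.
\end{equation}
The constant $C$ depends only on $M$ and $T$.
\end{proposition}

The idea is as follows. Each particle travels around a closed curve, and $X(\alpha)$ is the integral over $M$ of the circulation of $\alpha$ around these curves. Few of the curves are long, and Kelvin's theorem shows that they contribute little. Around a short curve, the circulation is approximately $\omega$ times the enclosed area. Because $\phi_T=\id$, this area can be expressed through the stream function of $v$. When we integrate, $X(\alpha)$ reappears \emph{with the opposite sign}, and we can solve for it.

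Throughout the section, $C$ and the constants in $O(\cdot)$ depend only on $M$ and $T$.

\subsection{Closed trajectories}

Let $c_x$ be the closed curve $t\mapsto\phi_t(x)$ and let $\ell(x)$ be its length. Since $\phi_t$ preserves $\mu$,
\begin{equation}\label{length}
\|\ell\|\le\sqrt T\,\eps,\qquad X(\theta)=\int_M\Big(\oint_{c_x}\theta\Big)\,d\mu(x).
\end{equation}
Cover $M$ by finitely many charts whose images are discs or half-discs. There is $r_0>0$ such that $c_x$ lies in one of them whenever $\ell(x)\le r_0$. In that case we take the cone over $c_x$ with vertex $x$ in the chart. This is a singular disc $S_x$ with boundary $c_x$. It lies within distance $C\ell(x)$ of $x$, and its area counted with multiplicity is at most $C\ell(x)^2$. By Stokes' theorem,
$$\Big|\oint_{c_x}\theta\Big|\le C\|\theta\|_{C^1}\,\ell(x)^2 ,$$
and this inequality is trivial when $\ell(x)>r_0$. With \eqref{length} it proves the first assertion of the proposition.

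Both terms on the left of \eqref{loopest} are now known to be $O(\|\alpha\|_{C^2}\eps^2)$. So we may assume that $\eps$ is small, and by linearity that $\|\alpha\|_{C^2}\le1$. We write $X=X(\alpha)$. When $\ell(x)\le r_0$, put $A(x)=\int_{S_x}\mu$. Then
\begin{equation}\label{short}
|A(x)|\le C\ell(x)^2,\qquad\Big|\oint_{c_x}\alpha-\omega(x)A(x)\Big|\le C\ell(x)^3 .
\end{equation}
Since $\eps$ is small, some $c_x$ has length at most $r_0$. As $M$ is connected, all the curves $c_x$ are freely homotopic. Hence they are all contractible.

\subsection{Kelvin's theorem along the loop}

We transport $\alpha$ by the loop, modulo exact forms. Put $\omega_t=\omega\circ\phi_t^{-1}$ and $\sigma_t=\omega_t-\omega$. Then $|\sigma_t|\le C$ and $|\sigma_t\circ\phi_t|\le C\ell$, so
\begin{equation}\label{sigma}
\|\sigma_t\|\le C\eps,\qquad\|\sigma_t\|_{L^4}\le C\eps^{1/2}.
\end{equation}
Define the function $q_t$, of mean zero, and the forms $\zeta_t$ and $\alpha_t$ by
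$$\omega_t\,\iota_{v_t}\mu=P(\omega_t\,\iota_{v_t}\mu)+dq_t,\qquad\zeta_t=-\int_0^tP(\omega_\tau\,\iota_{v_\tau}\mu)\,d\tau,\qquad\alpha_t=\alpha+\zeta_t .$$
All of these are of class $H^3$, hence $C^1$. Since $d(\omega_t\,\iota_{v_t}\mu)=v_t(\omega_t)\,\mu=-\partial_t\omega_t\,\mu$, we have $d\zeta_t=\sigma_t\mu$ and $d\alpha_t=\omega_t\mu$. By the Poincar\'e inequality, \eqref{gaffney} and \eqref{sigma},
\begin{equation}\label{qzeta}
\|q_t\|_{L^6}\le C\|v_t\|,\qquad\|\zeta_t\|_{L^6}\le C\|\zeta_t\|_{H^1}\le C\eps .
\end{equation}

Cartan's formula gives $\partial_t\alpha_t+\mathcal L_{v_t}\alpha_t=d\big(q_t+\alpha_t(v_t)\big)$, and therefore
\begin{equation}\label{weber}
\phi_t^*\alpha_t-\alpha=d\int_0^t\big(q_\tau+\alpha_\tau(v_\tau)\big)\circ\phi_\tau\,d\tau .
\end{equation}
At $t=T$ the left side is $\zeta_T$, which lies in $\Hs$, and the right side is exact. So both vanish, and the integral is a constant $\kappa$. This means that
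\begin{equation}\label{circulation}
\oint_{c_x}\alpha=\kappa-R(x)\quad\text{for all }x\in M,\qquad R=\int_0^T\big(q_t+\zeta_t(v_t)\big)\circ\phi_t\,dt .
\end{equation}
Put
$$Q=\int_0^T\!\!\int_M\zeta_t(v_t)\,d\mu\,dt .$$
Integrating \eqref{circulation} over $M$ gives $\kappa|M|=X+Q=O(\eps^2)$. By H\"older's inequality and \eqref{qzeta}, every measurable set $B\subset M$ therefore satisfies
\begin{equation}\label{bad}
\int_B\Big|\oint_{c_x}\alpha\Big|\,d\mu\le C\big(\eps^2|B|+\eps|B|^{5/6}+\eps^2|B|^{1/3}\big).
\end{equation}

We also need the leading term of $Q$. Put
$$\xi_t=\zeta_t+P(\omega\,\iota_{Y_t}\mu)=-\int_0^tP(\sigma_\tau\,\iota_{v_\tau}\mu)\,d\tau .$$
We have $\|\xi_t\|\le C\eps$ and $d\xi_t=\big(\sigma_t+Y_t(\omega)\big)\mu$, so $\|\xi_t\|_{L^4}\le C\eps$ by \eqref{gaffney}. Pairing the second expression for $\xi_t$ with $\xi_t$ and using \eqref{sigma}, we get
$$\|\xi_t\|^2\le\|\xi_t\|_{L^4}\int_0^t\|\sigma_\tau\|_{L^4}\|v_\tau\|\,d\tau\le C\eps^{5/2}.$$
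Since $v_t\in\Hs$, it follows that
\begin{equation}\label{Q}
Q=-\int_0^T\!\!\int_M\omega\,\mu(Y_t,v_t)\,d\mu\,dt+O(\eps^{9/4}).
\end{equation}

\subsection{The action function}

The form $\iota_{v_t}\mu$ is closed and pulls back to zero on $\partial M$. By the Hodge decomposition it can be written as an orthogonal sum
$$\iota_{v_t}\mu=dk_t+h_t .$$
Here $k_t$ vanishes on $\partial M$, or has mean zero if $M$ is closed. The form $h_t$ lies in the finite-dimensional space of smooth closed and coclosed $1$-forms that pull back to zero on $\partial M$. Put $N_t=\int_0^th_\tau\,d\tau$. Then
\begin{equation}\label{kN}
\|k_t\|_{L^6}\le C\|v_t\|,\qquad\|N_t\|_{L^\infty}\le C\eps .
\end{equation}
The form $*N_T$ is closed and the curves $c_x$ are contractible, so \eqref{length} gives
$$0=X(*N_T)=\int_0^T\!\!\int_M*N_T\wedge\iota_{v_t}\mu\,dt=-\|N_T\|^2 .$$
Thus $N_0=N_T=0$. Since $\partial_t(\phi_t^*N_t)=\phi_t^*\big(h_t+d(N_t(v_t))\big)$, we obtain
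\begin{equation}\label{da}
\int_0^T\phi_t^*(\iota_{v_t}\mu)\,dt=da,\qquad a=\int_0^T\big(k_t-N_t(v_t)\big)\circ\phi_t\,dt .
\end{equation}
The function $a$ vanishes on $\partial M$. By \eqref{length} and \eqref{kN},
\begin{equation}\label{abounds}
\|a\|\le C\eps,\qquad\int_B|a|\,d\mu\le C\big(\eps|B|^{5/6}+\eps^2|B|^{1/2}\big)
\end{equation}
for every measurable set $B$.

The pairing of $a$ with $\omega$ can be computed exactly. By Stokes' theorem and \eqref{da},
$$\int_M\omega a\,d\mu=\int_M\alpha\wedge da=\int_0^T\!\!\int_M\alpha\wedge\phi_t^*(\iota_{v_t}\mu)\,dt .$$
Exact forms contribute nothing to the last integral, since $v_t\in\Hs$. So by \eqref{weber} we may replace $\alpha$ by $\phi_t^*\alpha_t$. After a change of variables this gives
\begin{equation}\label{pairing}
\int_M\omega a\,d\mu=\int_0^T\!\!\int_M\alpha_t(v_t)\,d\mu\,dt=X+Q .
\end{equation}

\subsection{The area enclosed by a short trajectory}

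Divide $M$ into the sets
$$G=\{x:\ \ell(x)\le\eps^{1/4}\text{ and }|a(x)|\le\eps^{1/4}\},\qquad B=M\setminus G .$$
By Chebyshev's inequality, \eqref{length} and \eqref{abounds},
\begin{equation}\label{B}
|B|\le C\eps^{3/2}.
\end{equation}
Since $\eps$ is small, we have $|G|\ge|M|/2$, the function $A$ is defined on $G$, and $|A+a|<|M|/2$ there. We claim that there is a constant $b$ such that
\begin{equation}\label{area}
A+a=b\ \text{ on }G,\qquad|b|\le C\eps,\qquad b\int_M\omega\,d\mu=0 .
\end{equation}

Join a point $x_0\in G$ to a point $x_1\in M$ by a smooth arc $\beta\colon[0,1]\to M$, and consider the cylinder $F(r,t)=\phi_t(\beta(r))$, oriented by $dr\wedge dt$. Its boundary is $c_{x_1}-c_{x_0}$, and by \eqref{da}
$$\int_F\mu=-\int_\beta da=a(x_0)-a(x_1).$$
If $x_1\in G$, then $F+S_{x_0}-S_{x_1}$ is an integral $2$-cycle, so the integral of $\mu$ over it lies in $|M|\Z$. That integral is $(A+a)(x_0)-(A+a)(x_1)$, which is less than $|M|$ in absolute value, and hence zero. So $A+a$ equals a constant $b$ on $G$. Averaging over $G$ and using \eqref{short} and \eqref{abounds}, we get $|b|\le C\eps$.

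If $M$ is closed, then $\int_M\omega\,d\mu=\int_Md\alpha=0$. Otherwise take $x_1\in\partial M$, so that $a(x_1)=0$ and $c_{x_1}\subset\partial M$. Then $F+S_{x_0}$ is an integral cycle relative to $\partial M$. The integral of $\mu$ over it is $b$, so $b\in|M|\Z$ and therefore $b=0$. This proves \eqref{area}.

\subsection{End of the proof}

By \eqref{bad} and \eqref{B}, the set $B$ contributes $O(\eps^{9/4})$ to the integral for $X$ in \eqref{length}. On $G$ we use \eqref{short}, together with $\int_G\ell^3\,d\mu\le\eps^{1/4}\|\ell\|^2$. With \eqref{area} we obtain
\begin{align*}
X&=\int_G\omega A\,d\mu+O(\eps^{9/4})=\int_G\omega\,(b-a)\,d\mu+O(\eps^{9/4})\\
&=-\int_M\omega a\,d\mu+\int_B\omega\,(a-b)\,d\mu+O(\eps^{9/4}).
\end{align*}
The integral over $B$ is $O(\eps^{9/4})$ by \eqref{abounds}, \eqref{B} and \eqref{area}. So \eqref{pairing} gives
$$X=-X-Q+O(\eps^{9/4}).$$
Substituting \eqref{Q} and dividing by $2$ yields \eqref{loopest}. This completes the proof of Proposition~\ref{loopprop}.\qed

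\section{Other open questions}\label{questions}

Theorem~\ref{jacobi} says nothing about the borderline time $T=\tconj$, where terms of higher order must decide. We also do not know when the second minimizing sequence in Theorem~\ref{cutlocus}(4) can be replaced by a second classical geodesic. This is a part of the two-point boundary value problem, which we have not addressed.

Le Brigant and Preston~\cite{LBP} ask whether the steady flow with stream function $\sin x+\sin y$ has conjugate points. We have not decided this. By Theorem~\ref{jacobi} the question is now equivalent to a nonlinear one: the flow has no conjugate points if and only if it is a local minimizer in mean square on every time interval.

Finally, our proof uses the Lipschitz continuity of the vorticity and of the flow maps. It would be interesting to know which flows with merely bounded vorticity are local minimizers, since their pressure need not satisfy Brenier's condition on any time interval.

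\section*{Appendix}

\begin{proof}[Proof of Proposition~\ref{morse}]
Define $\Lambda_t$ on $\Hs$ by $\langle\Lambda_tY,Z\rangle=\langle\gamma_{t*}Y,\gamma_{t*}Z\rangle$. These operators are symmetric, positive and invertible, and they depend continuously on $t$ in norm. For $z\in\Hs$, let $Y^z$ be the solution of the linear ordinary differential equation
\begin{equation}\label{jacobieq}
\Lambda_t\dot Y+KY=z,\qquad Y_0=0 .
\end{equation}
For $z\in\g$, differentiating the identity $P(\gamma_t^*u_t^\flat)=u_0^\flat$ with respect to $u_0$ in the direction $z$ gives the well-known formula~\cite{EMP}
$$D\exp(tu_0)(tz)=D\gamma_t\,Y^z_t .$$
Let $I_t$ denote the index form on $H^1_0([0,t];\Hs)$. Its symmetric bilinear form is $\int_0^t\langle\Lambda\dot Y+KY,\dot Z\rangle\,d\tau$. So its null space consists of the solutions of \eqref{jacobieq} that vanish at time $t$.

Suppose $\gamma_t$ is not conjugate to the identity, and let $Y=Y^{z_0}$ be in this null space. For every $z\in\g$, an integration by parts gives
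$$\langle z_0,Y^z_t\rangle=\int_0^t\langle\Lambda\dot Y+KY,\dot Y^z\rangle\,d\tau=\int_0^t\langle\dot Y,\Lambda\dot Y^z+KY^z\rangle\,d\tau=\langle Y_t,z\rangle=0 .$$
Since $D\exp(tu_0)$ is onto, the fields $Y^z_t$ fill the dense subspace $\gamma_t^*\g$ of $\Hs$. Hence $z_0=0$, and the null space is trivial.

Let $m(t)$ be the infimum of $I_t(Y)$ subject to $\|\dot Y\|_t=1$. Rescaling time to $[0,1]$ shows that $m$ is continuous and that $m(t)\to1$ as $t\to0$. Suppose $m(t)=0$, and let $Y$ be a weak limit of a minimizing sequence. Along the sequence the first term of $I_t$ is bounded below by a positive constant, and the second term is weakly continuous. So the second term is negative at $Y$, and $Y\ne0$. Moreover $I_t(Y)\le0$. As $I_t$ is nonnegative, $Y$ lies in its null space, and $\gamma_t$ is conjugate to the identity. Hence $m(T)>0$ for $T<\tconj(u_0)$, which is the first assertion.

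Now let $t_0=\tconj(u_0)<T$. By the Fredholm property there is a nonzero $z\in\g$ with $Y^z_{t_0}=0$. Let $Y$ equal $Y^z$ on $[0,t_0]$ and zero on $[t_0,T]$. Then $I_T(Y)=0$. But $Y$ is not in the null space of $I_T$, since a solution of \eqref{jacobieq} that vanishes on an interval vanishes identically. So $I_T$ takes negative values. By density it does so at a smooth field $Y$ with compact support in $(0,T)$. Approximate $\gamma_*Y$ in $C^1([0,T];H^{s-2})$ by smooth fields $W_t\in\g$ that vanish at $t=0$ and $t=T$. By \eqref{pull}, $\gamma^*W$ then approximates $Y$ in $H^1_0([0,T];\Hs)$, which proves the second assertion.
\end{proof}

\end{document}
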